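\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lv}{\operatorname{lv}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
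\newcommand{\cW}{\mathcal{W}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{CiteThm}{Theorem}
\newtheorem{BigThm}{Theorem}
\newtheorem{BigCoro}[BigThm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\title[Splitting compact quotients]{Splitting compact quotients of reductive homogeneous spaces and of higher rank group manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G/H$ be a reductive homogeneous space and $\Gamma$ a discrete subgroup of $G$ acting on it properly discontinuously and cocompactly. We prove that $\Gamma$ is virtually a direct product of word hyperbolic groups and of irreducible uniform lattices of higher rank, and that the ranks of the factors add up to the difference between the real ranks of $G$ and $H$. We apply this to the action of $G\times G$ on a simple group $G$. For $G=\PSL(2,\R)$, the compact quotients are closed anti-de Sitter $3$-manifolds and have large deformation spaces. In higher rank, we find that a compact quotient whose group does not split is, up to a bounded twist, the quotient by a uniform lattice. For $G=\SL(n,\R)$ with $n\geq 3$, there are no other compact quotients.
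\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Closed AdS $3$-manifolds and group manifolds}

A Lie group $G$ is a homogeneous space of $G\times G$, acting by $(g_1,g_2)\cdot x=g_1xg_2^{-1}$. We then call it a \emph{group manifold}. For $G=\PSL(2,\R)$ this is the model of anti-de Sitter geometry in dimension $3$, and its compact quotients are well understood.

\begin{CiteThm}[Kulkarni--Raymond \cite{KR}, Kassel \cite{Kas09}]
Up to exchanging the factors, the torsion-free groups acting properly discontinuously and cocompactly on $\PSL(2,\R)$ are the groups $(j,\rho)(\pi_1(S))$, where $S$ is a closed surface, $j$ is Fuchsian, and there is a $(j,\rho)$-equivariant map of the hyperbolic plane with Lipschitz constant less than $1$.
\end{CiteThm}

Tholozan \cite{Tho14} proved that the space of such pairs is homeomorphic to the product of Teichm\"uller space with the space of non-Fuchsian representations. In particular, most of these groups are Zariski dense in $G\times G$. The description as a graph over a uniform lattice extends to all simple groups of real rank one \cite{Kob93,Kas08}.

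Those arguments use that the diagonal cuts the Weyl chamber of $G\times G$ in two, which fails in higher rank. There are also new examples. Since $\mathrm U(n,1)$ acts properly and transitively on $\SO(2n,2)/\SO(2n,1)$, a product of uniform lattices of $\mathrm U(n,1)$ and $\SO(2n,1)$ acts properly and cocompactly on $\SO(2n,2)$. The second lattice can be replaced by groups that are not isomorphic to any lattice \cite{MST}. We will see that products are the only new phenomenon.

\subsection{Compact quotients of reductive homogeneous spaces}

The question is best asked in a wider setting. Let $G$ be the identity component of a real reductive algebraic group, and $H$ a closed connected subgroup stable under a Cartan involution. All ranks are real ranks, and the \emph{corank} of $G/H$ is
\[r=\rk G-\rk H~.\]
A \emph{compact quotient} of $G/H$ is its quotient by a discrete group $\Gamma\subset G$ acting properly and cocompactly. It is \emph{standard} if $\Gamma$ is virtually a uniform lattice in a connected reductive subgroup of $G$. Kobayashi conjectured that a space with compact quotients has standard ones. Most work since \cite{Kob89,Ben96} has consisted in finding obstructions, and we refer to \cite{KMT} for the strongest ones. On the structure of $\Gamma$, the main result is the following. Here $\mu$ is the Cartan projection and $|\gamma|$ the word length.

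\begin{CiteThm}[Kassel--Tholozan \cite{KT}]
If $\Gamma$ acts properly and cocompactly on $G/H$, then $\Gamma$ is finitely generated, and there are $c,C>0$ such that $\operatorname{dist}(\mu(\gamma),\mu(H))\geq c|\gamma|-C$ for all $\gamma\in\Gamma$. If $r=1$, then $\Gamma$ is word hyperbolic.
\end{CiteThm}

\subsection{The splitting theorem}

Our main result describes $\Gamma$ in every corank. Let us assign rank $1$ to an infinite word hyperbolic group, and to a lattice the rank of its ambient group.

\begin{BigThm}\label{t:main}
Let $\Gamma$ be a discrete group acting properly and cocompactly on a reductive homogeneous space $G/H$ of corank $r$. Then a finite index subgroup of $\Gamma$ is a direct product in which each factor is
\begin{itemize}
\item either an infinite word hyperbolic group,
\item or an irreducible uniform lattice in a semisimple Lie group of rank at least $2$.
\end{itemize}
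The sum of the ranks of the factors is $r$.
\end{BigThm}

Nothing is assumed on the simple factors of $G$ or on the Zariski closure of $\Gamma$. Theorem \ref{t:dense} below says how the factors sit in $G$. Let us call $\Gamma$ \emph{indecomposable} if no finite index subgroup is a direct product of two infinite groups.

\begin{BigCoro}\label{c:main}
The group $\Gamma$ is word hyperbolic if and only if $r\leq1$. If $r\geq 2$ and $\Gamma$ is indecomposable, then the quotient is standard.
\end{BigCoro}

\begin{rmk}
We do not classify the hyperbolic factors, so Theorem \ref{t:main} does not settle Kobayashi's conjecture. It shows that a non-standard quotient of corank at least $2$ has to be decomposable.
\end{rmk}

\subsection{Applications to group manifolds}

Say that $\Gamma\subset G\times G$ is of \emph{lattice type} if, up to finite index and exchange of the factors, it is the graph of a representation with relatively compact image of a uniform lattice of $G$.

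\begin{BigThm}\label{t:group}
Let $G$ be a connected simple linear Lie group of rank at least $2$, and let $\Gamma\subset G\times G$ be a discrete group acting properly and cocompactly on $G$. If $\Gamma$ is indecomposable, then it is of lattice type.
\end{BigThm}

For the groups that most directly generalize $\PSL(2,\R)$, we can also exclude products.

\begin{BigThm}\label{t:sl}
For $n\geq3$, every discrete subgroup of $\SL(n,\R)\times\SL(n,\R)$ acting properly and cocompactly on $\SL(n,\R)$ is of lattice type.
\end{BigThm}

\subsection{Structure of the article and strategy of the proof}

Section \ref{s:prelim} recalls the tools and states the theorem for Zariski dense groups. In Section \ref{s:measure} we construct a Bowen--Margulis--Sullivan measure $m$ on $\Gamma\backslash G$ from a linear form that is \emph{negative} on the coroots of $H$. Cocompactness then makes $m$ finite modulo the split torus of $H$, which gives an action of $\R^r$ on a probability space. In Section \ref{s:walls} we show that its orbits return along walls of the Weyl chamber, and that each such wall forces $m$ either to split or to be invariant under a rank one subgroup. Section \ref{s:split} turns the splitting of $m$ into a splitting of $\Gamma$. Section \ref{s:group} deals with group manifolds. The reduction to the Zariski dense case is in the appendix.

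The closest earlier results are the theorems of Kleiner--Leeb \cite{KL} and Quint \cite{Q05} on convex cocompact groups, and above all that of Fr\k aczyk--Lee \cite{FL}: a Zariski dense group with a finite Bowen--Margulis--Sullivan measure is virtually a product of lattices and of subgroups of rank one factors. We follow their idea of proving that such a measure has a product structure and extra invariance. Their proof uses the entropy method of Einsiedler--Katok \cite{EK}, which needs a finite invariant measure. Ours is infinite, and our hyperbolic factors may be Zariski dense in groups of any rank. We use instead a Hopf argument along singular directions, in the spirit of Margulis \cite{Mar}, and a holonomy group like Brin's transitivity group. Conformal measures are built by the method of Patterson \cite{Pat} and Quint \cite{Q02b}.

\section{Cartan projections, limit cones and conformal measures}\label{s:prelim}

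\subsection{The Zariski dense case}

In Sections \ref{s:prelim} to \ref{s:split} we assume that $G=Z\times G_{ss}$, where $Z$ is a vector group and $G_{ss}$ is semisimple with trivial center and no compact factor. We write $\pr$ for the projection to $G_{ss}$.

\begin{thm}\label{t:dense}
Let $\Gamma$ be an infinite discrete group acting properly and cocompactly on $G/H$. Assume that $\pr$ is injective on $\Gamma$, with Zariski dense image. Then there is a decomposition $G_{ss}=G_0\times G_1\times\dots\times G_s$ such that the direct product of the groups $\Gamma_i=\Gamma\cap ZG_i$ has finite index in $\Gamma$, and
\begin{itemize}
\item[(i)] $\pr\Gamma_0$ is a uniform lattice in $G_0$,
\item[(ii)] for $i\geq1$, $\Gamma_i$ is word hyperbolic and $\pr\Gamma_i$ is Anosov with respect to some simple root of $G_i$,
\item[(iii)] $r=\rk G_0+s$.
\end{itemize}
\end{thm}

Fix a Cartan involution preserving $H$. Let $K$ be the associated maximal compact subgroup, and $\fa=\operatorname{Lie}A$ a Cartan subspace containing a Cartan subspace $\fa_H=\operatorname{Lie}A_H$ of $H$. It contains $\fz=\operatorname{Lie}Z$. Let $W$ be the Weyl group. We identify $\fa$ with its dual by a $W$-invariant scalar product, write $q=q_H+q^\perp$ along $\fa_H\oplus\fa_H^\perp$, and denote by $\BB_\ell$ the ball of radius $\ell$ in $\fa$.

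A closed chamber $\fa^+$ will be chosen in Lemma \ref{l:extremal}. It determines the simple roots $\Pi$, the minimal parabolic subgroups $P^\pm=MAN^\pm$, and $\mu:G\to\fa^+$. We write $\mu(q)$ for $\mu(e^q)$, and set
\[B_\ell=\{g\in G : |\mu(g)|\leq\ell\}~,\qquad Y=\Gamma\backslash G~.\]
Let $Y_\ell$ be the image of $B_\ell$ in $Y$, and $|y|$ the least $\ell$ such that $y\in Y_\ell$. We fix a compact set $\cC$, right invariant under $K$, with $G=\Gamma\cC H$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Limit cone and growth}

The \emph{limit cone} $\cL(\Delta)$ of a discrete group $\Delta$ is the asymptotic cone of $\mu(\Delta)$. We write $\cL=\cL(\Gamma)$. The set $W\cL(\Delta)$ is symmetric about $0$.

\begin{CiteThm}[Benoist \cite{Ben97}, see also \cite{Q02a}]
Assume that $\pr\Delta$ is Zariski dense. There is a finite set $F\subset\Delta$ such that for all $g,g'\in G$, some $f\in F$ satisfies
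\begin{equation}\label{e:product}
|\mu(gfg')-\mu(g)-\mu(g')|\leq C~.
\end{equation}
The cone $\cL(\Delta)$ is convex and $\mu(\Delta)$ stays within bounded distance of it. The rays through the Jordan projections of loxodromic elements are dense in it.
\end{CiteThm}

The inequality of Kassel--Tholozan, which we call \emph{sharpness}, gives $W\cL\cap\fa_H=\{0\}$ and
\begin{equation}\label{e:sharp}
|a|\leq C\,(1+|a^\perp|+|y|+|ye^a|)\qquad(y\in Y,\ a\in\fa)~.
\end{equation}

Let $\psi_\Gamma$ be Quint's growth indicator \cite{Q02a}. For a unit vector $u\in\fa^+$, $\psi_\Gamma(u)$ is the infimum, over open cones containing $u$, of the abscissa of convergence of $\sum e^{-t|\mu(\gamma)|}$ restricted to $\mu(\gamma)$ in the cone. We put $\psi=\psi_\Gamma\circ\mu$ on $\fa$. This function is homogeneous, even, $W$-invariant and upper semicontinuous. It is finite and non-negative on $W\cL$, and equal to $-\infty$ elsewhere.

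\subsection{Conformal measures}

Let $\cF=G/P^+$ and $\cF^-=G/P^-$, with base points $\xi_0$ and $\eta_0$. Define $\beta^\pm:G\to\fa$ by $g\in Ke^{\beta^\pm(g)}N^\pm$, and the Iwasawa cocycles by $\sigma^\pm(g,kP^\pm)=\beta^\pm(gk)$ for $k\in K$. We write $\sigma=\sigma^+$. Recall that $|\sigma^\pm(g,\cdot)|\leq|\mu(g)|$, and that $\scal u{\sigma(g,\cdot)}\leq\scal u{\mu(g)}$ for $u\in\fa^+$.

Let $\cN\subset N^-$ be compact and $g=ke^{\mu(g)}k'$. If $k'\xi=n\xi_0$ with $n\in\cN$, then
\begin{equation}\label{e:shadow}
g=g_1e^{\mu(g)}g_2~,\qquad g_2\xi=\xi_0~,\qquad g_1\xi_0=g\xi~,
\end{equation}
where $g_1=ke^{\mu(g)}ne^{-\mu(g)}$ and $g_2=n^{-1}k'$ are bounded in terms of $\cN$. In particular $\sigma(g,\xi)-\mu(g)$ is bounded.

Given $\phi\in\fa$, a \emph{conformal pair} consists of probability measures $\nu$ on $\cF$ and $\nu^-$ on $\cF^-$ such that, for all $\gamma\in\Gamma$,
\[\nu(\gamma E)=\int_Ee^{-\phi(\sigma(\gamma,\xi))}\,d\nu(\xi)~,\qquad\nu^-(\gamma E)=\int_Ee^{\phi(\sigma^-(\gamma,\eta))}\,d\nu^-(\eta)~.\]
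Their supports are $\Gamma$-invariant, hence Zariski dense.

\section{A measure which is finite modulo $A_H$}\label{s:measure}

\subsection{An extremal direction}

The next lemma uses only the properties of $\psi$ listed above, and that $\{\psi\geq0\}$ is a non-zero cone meeting $\fa_H$ only at $0$. It will be applied to a second function in Section \ref{s:split}.

\begin{lem}\label{l:extremal}
There are $c_0\geq0$, $\lambda\notin\fa_H$, $v'\in\fa_H$ and a chamber $\fa^+$ containing $\lambda$ and $v'$ such that, with $\phi=c_0\lambda-v'$:
\begin{itemize}
\item[(i)] $\psi(q)+\scal{v'}q\leq c_0|\lambda||q|$ for all $q$, with equality at $\lambda$,
\item[(ii)] $\psi(q)<|\phi(q)|$ for all $q\in\R\lambda+\fa_H$ outside $\R\lambda$,
\item[(iii)] $N_H^\pm=N^\pm\cap H$ are opposite maximal unipotent subgroups of $H$, and $\phi(\beta^+(n))\leq C-c|\mu(n)|$ for $n\in N_H^-$,
\item[(iv)] every root vanishing on $v'$ vanishes on $\fa_H$.
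\end{itemize}
\end{lem}

\begin{proof}
For $v\in\fa_H$, let $\cM(v)$ be the maximum of $\psi(q)+\scal vq$ on the compact set $\{\psi\geq0,\ |q^\perp|=1\}$. The function $\cM$ is convex, even and non-negative. It is invariant under the Weyl group of $H$, whose elements extend to elements of $W$. Where $\cM$ is differentiable, set $v'=v+\cM(v)\nabla\cM(v)$. This is the gradient of $\frac12(|v|^2+\cM^2)$, so $v\mapsto v'$ is injective with $1$-Lipschitz inverse. We can thus choose a point of differentiability $v$, off the walls of $H$, for which (iv) holds.

Let $c_0=\cM(v)$ and let $\lambda$ realize the maximum. Every maximizer $q$ has $q_H=\nabla\cM(v)$. Hence $\phi=c_0\lambda^\perp-v$. For all $q$,
\[\psi(q)\leq c_0|q^\perp|-\scal vq~.\]
On $\R_+\lambda+\fa_H$ the right side is $\phi(q)$, and equality holds only on $\R_+\lambda$. This gives (ii). Adding $\scal{v'}q$ and using Cauchy--Schwarz gives (i). By (i), $\lambda$ maximizes $\scal{v'}\cdot$ on its $W$-orbit, so $\lambda$ and $v'$ lie in a common closed chamber $\fa^+$.

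By convexity and invariance, $\nabla\cM(v)$ lies in the closure of the open chamber of $H$ containing $v$. So $v'$ lies in that open chamber, and $N_H^\pm$ are the unipotent subgroups attached to it. For $n\in N_H^-$ we have $\beta^+(n)\in\fa_H$, and $-\phi(\beta^+(n))=\scal v{\beta^+(n)}$ is a positive combination of the numbers $\log\|ne_i\|\geq0$, where the $e_i$ are unit highest weight vectors for multiples of the fundamental weights of $H$. The orbit map $n\mapsto(ne_i)_i$ is a closed embedding of varieties, so $\|n\|$ is bounded by a power of $\max\|ne_i\|$, up to a constant. This proves (iii).
\end{proof}

\begin{prop}
There is a conformal pair $(\nu,\nu^-)$ for $\phi$.
\end{prop}

\begin{proof}
Put $\hat\lambda=\lambda/|\lambda|$, $v''=v'+\hat\lambda\in\fa^+$ and $t_0=c_0|\lambda|+1$, so that $\phi=t_0\hat\lambda-v''$. By (i), $\psi(q)+\scal{v''}q\leq t_0|q|$, with equality exactly on $\R_+\lambda$. So the series $\sum_\gamma e^{\scal{v''}{\mu(\gamma)}-t|\mu(\gamma)|}$ has abscissa of convergence $t_0$, and its part outside any conical neighbourhood of $\lambda$ has smaller abscissa. Following \cite{Pat}, multiply its terms by $h(|\mu(\gamma)|)$, where $h$ is increasing and $h(x+1)/h(x)\to1$, to make it diverge at $t_0$.

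For $t>t_0$, consider the probability measure on $\Gamma\times\cF$ with density proportional to
\[\omega_t(\gamma,\xi)=h(|\mu(\gamma)|)\,e^{\scal{v''}{\sigma(\gamma,\xi)}-t|\mu(\gamma)|}\]
with respect to the counting measure times the $K$-invariant probability $\Leb$. By \eqref{e:shadow}, the mass of $\{\gamma\}\times\cF$ is comparable to the corresponding term of the series, and the conditional law of $\xi$ has bounded density. So, as $t\to t_0$, we have $\gamma\to\infty$ and $\mu(\gamma)/|\mu(\gamma)|\to\hat\lambda$ in probability. Moreover \eqref{e:shadow} holds with probability close to $1$ if $\cN$ is large.

If $g_1\to g$ in \eqref{e:shadow}, then $\gamma K$ converges to the endpoint of the ray $ge^{\R_+\lambda}K$ in the visual boundary of $G/K$. The formula for the Busemann function of this ray gives, for fixed $\gamma_0\in\Gamma$,
\[|\mu(\gamma_0\gamma)|-|\mu(\gamma)|-\scal{\hat\lambda}{\sigma(\gamma_0,\gamma\xi)}\longrightarrow0\quad\text{in probability.}\]
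Therefore the bounded ratio $\omega_t(\gamma_0\gamma,\xi)/\omega_t(\gamma,\xi)$ is asymptotic in probability to $e^{-\phi(\sigma(\gamma_0,\gamma\xi))}$. Any weak limit $\nu$ of the law of $\gamma\xi$ is thus conformal. Since $\psi$ is even, the same construction for $-\fa^+$, $-\lambda$ and $-v'$ gives $\nu^-$.
\end{proof}

\subsection{The measure $m$}

The map $g\mapsto(g\xi_0,g\eta_0)$ has fibers $gMA$. Using the Haar measure of $MA$ on them, define
\[dm(g)=e^{\phi(\beta^+(g)-\beta^-(g))}\,d\nu(g\xi_0)\,d\nu^-(g\eta_0)\,d\mathrm{Haar}_{MA}~.\]
This is a non-zero Radon measure, left invariant under $\Gamma$ and right invariant under $MA$. We also denote by $m$ the induced measure on $Y$. In the coordinates $G=KA\cdot N^-$, it is the integral, against a Radon measure $\hat\nu^-$ on $KA$, of the measures
\begin{equation}\label{e:leaf}
dm_g(n)=e^{\phi(\beta^+(gn))}\,d\nu(gn\xi_0)\qquad(n\in N^-)~.
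\end{equation}
For $a\in\fa$ and $\ell\geq0$, set
\[f_\ell(a)=m(Y_\ell\cap Y_\ell e^{-a})~,\qquad X_\ell=\cC\cdot\{n\in N_H^- : |\mu(n)|\geq\ell\}\cdot\exp(\fa_H\cap\BB_1)~.\]

\begin{lem}\label{l:estimates}
The following estimates hold.
\begin{itemize}
\item[(a)] $f_\ell(a)\leq Ce^{C\ell-|\phi(a)|}\,\#\{\gamma\in\Gamma : |\mu(\gamma)-\mu(a)|\leq2\ell\}$.
\item[(b)] If $\cK\subset\R\lambda+\fa_H$ is a closed cone meeting $\R\lambda$ only at $0$, then $f_\ell(a)\leq Ce^{C\ell-c|a|}$ for $a\in\cK+\BB_\ell$.
\item[(c)] $m(X_\ell)\leq Ce^{-c\ell}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Suppose that $ge^a=\gamma g'$ with $g,g'\in B_\ell$. Then $\mu(\gamma)$ is within $2\ell$ of $\mu(a)$, and $\sigma(\gamma,g'\xi_0)$ is within $2\ell$ of $a$. For fixed $\gamma$, the flag $g\xi_0$ thus lies in a set of $\nu$-measure at most $e^{C\ell-\phi(a)}$. The remaining factors in $m$ contribute at most $Ce^{C\ell}$. Finally, $f_\ell$ is even.

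(b) If $\ell$ is a small enough fraction of $|a|$, then Lemma \ref{l:extremal}(ii), the definition of $\psi$ and compactness bound the number of elements in (a) by $Ce^{|\phi(a)|-c|a|}$. Otherwise, use $f_\ell\leq m(B_\ell)\leq Ce^{C\ell}$.

(c) On $X_\ell$, the function $\beta^-$ is bounded, and $\beta^+$ differs from $\beta^+(n)$ by a bounded amount. Apply Lemma \ref{l:extremal}(iii).
\end{proof}

\subsection{The drift}

The group $A_H$ acts freely and properly on $Y$. Let $\Omega\subset Y$ be a Borel section of this action, minimizing $|y|$ on each orbit, and write $m$ as the product of a measure $\Prob$ on $\Omega$ with the Lebesgue measure of $\fa_H$. Since $G=\Gamma\cC N_H^-A_H$, Lemma \ref{l:estimates}(c) shows that $\Prob$ is finite and that $\Prob(|y|>\ell)\leq Ce^{-c\ell}$. We normalize it to be a probability.

The group $\fa/\fa_H\simeq\R^r$ acts on $(\Omega,\Prob)$. We denote this action by $y\cdot t$, and define a cocycle $\kappa(t,y)\in t+\fa_H$ by
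\[y\cdot t=ye^{\kappa(t,y)}~.\]
It is integrable by \eqref{e:sharp}. For $\ell\geq1$ and $\cW\subset\fa$, thickening $\Omega$ in the direction of $A_H$ gives
\begin{equation}\label{e:compare}
\Prob\big(|y|\leq\ell,\ |y\cdot t|\leq\ell,\ \kappa(t,y)\in\cW\big)\leq C\int_{\cW+\BB_1}f_{\ell+2}(a)\,da~.
\end{equation}
By Birkhoff's theorem, $\kappa(jt,y)/j$ converges almost surely, as $|j|\to\infty$ in $\Z$, to a limit $D_y(t)$. By the cocycle identity, this limit is invariant under the whole action and linear in $t$. Thus $D_y$ is a projection of $\fa$ with kernel $\fa_H$. Its image has dimension $r$ and is contained in $W\cL$.

\begin{lem}\label{l:drift}
Almost surely, $D_y(\lambda)=\lambda$.
\end{lem}

\begin{proof}
Let $\cK$ be the closed cone spanned by the rays through $\lambda+h$, for $h\in\fa_H$ with $|h|\geq\epsilon$. By \eqref{e:compare} and Lemma \ref{l:estimates}(b), the probability that $\kappa(j\lambda,y)\in\cK$ tends to $0$ as $j\to+\infty$.
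\end{proof}

\section{Recurrence along walls}\label{s:walls}

For $I\subset\Pi$, let $P_I^\pm=L_IU^\pm$ be the standard parabolic subgroups whose Levi factor has simple roots $I$, and $\zeta^\pm$ the base points of $G/P_I^\pm$. Put $N_I^\pm=N^\pm\cap L_I$ and $\cF_I=L_I\xi_0$. Let $S_I$ be the group generated by $N_I^+$ and $N_I^-$, and $W_I$ its Weyl group.

\begin{definition}
A subspace $\fb\subset\fa$ is \emph{transient} if $\int_{\fb+\BB_\ell}f_\ell<\infty$ for all $\ell$. A subset $I\subsetneq\Pi$ is \emph{recurrent} if there are a transient subspace $\fb$, numbers $\ell,c>0$, and closed sets $\cW_j\subset\fa$, each within distance $\ell$ of a translate of $\fb$, such that
\begin{itemize}
\item on $\cW_j$ we have $|\alpha|\leq\ell$ for $\alpha\in I$, and $\alpha\geq j$ for $\alpha\in\Pi\smallsetminus I$,
\item $m\{y\in Y_\ell : ye^a\in Y_\ell\text{ for some }a\in\cW_j\}\geq c$ for all $j$.
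\end{itemize}
\end{definition}

By Lemma \ref{l:estimates}(b), every subspace of $\R\lambda+\fa_H$ not containing $\lambda$ is transient.

\begin{prop}\label{p:wall}
Let $I$ be recurrent. Let $G''$ be the product of the simple factors of $G_{ss}$ whose simple roots all belong to $I$, and $I'$ the set of the other roots of $I$. Then $\nu$, $\nu^-$ and $m$ are product measures with respect to $G''$ and its complementary factor. Moreover $m$ is right invariant under $S_{I'}$, and $\scal\phi\alpha>0$ for all $\alpha\in I'$.
\end{prop}

The proof occupies the next two subsections.

\subsection{The Hopf argument}

\begin{lem}\label{l:transport}
Let $\fb$ be transient and $\ell,\epsilon>0$. There is $C$ such that, for every $\cW$ within distance $\ell$ of a translate of $\fb$ and every Borel set $F\subset Y$,
\[m\{y\in Y_\ell : y\exp(a+\BB_1)\subset F\text{ for some }a\in\cW\}\leq\epsilon+Cm(F)~.\]
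\end{lem}

\begin{proof}
Let $E$ be the set of $y\in Y_\ell$ for which $\{b\in\fb+\BB_{2\ell+2} : ye^b\in Y_\ell\}$ has volume at most $C_1$. By transience, $m(Y_\ell\smallsetminus E)\leq\epsilon$ for $C_1$ large. The part of our set lying in $E$ has measure at most a constant times
\[\int_{\cW+\BB_1}m(E\cap Fe^{-a})\,da=\int_F\operatorname{vol}\{a\in\cW+\BB_1 : ze^{-a}\in E\}\,dm(z)\leq C_1m(F)~.\qedhere\]
\end{proof}

Taking for $F$ the set of endpoints shows that, after changing $\ell$, $c$ and thickening $\cW_j$, the second condition of recurrence also holds with $ye^{-a}$ in place of $ye^a$. The situation is then symmetric in $\nu$ and $\nu^-$.

Let $P_I^+$ act on the compact space of probability measures on $\cF_I$ by
\[p\star\tau=\text{the normalization of }p_*\big(e^{-\phi(\sigma(p,\cdot))}\tau\big)~.\]
The group $U^+$ and the split center of $L_I$ act trivially. Let $\nu_I$ be the image of $\nu$ in $G/P_I^+$, and $\nu_\zeta$ the conditional measures. For $g\zeta^+$ in a $\Gamma$-invariant set of full $\nu_I$-measure, let $R(g)$ be the probability on $\cF_I$ proportional to $e^{\phi(\sigma(g,\xi))}d\nu_{g\zeta^+}(g\xi)$. Conformality and the cocycle identity give
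\[R(\gamma g)=R(g)~,\qquad R(gp)=p^{-1}\star R(g)\qquad(\gamma\in\Gamma,\ p\in P_I^+)~.\]
For every $g\in G$, define a non-zero Radon measure on $U^-\times\cF_I$ by
\[d\nu_g(u,\xi)=e^{\phi(\sigma(gu,\xi))}\,d\nu(gu\xi)~.\]
It depends continuously on $g$, we have $\nu_{\gamma g}=\nu_g$, and its conditional measure over $u$ is $R(gu)$. Its restriction to the cell $U^-\times N_I^-\xi_0\simeq N^-$ is $m_g$, up to a positive continuous density depending only on the second variable. Recall that a vague limit of product measures is a product measure.

\begin{lem}\label{l:hopf}
There is $g\in G$ such that $\nu_g$ is a product measure.
\end{lem}

\begin{proof}
We first obtain this on the cell. Let $\mathcal T_j$ be the set of $g\in KA$ for which there are $n_1\in N^-$, $a\in\cW_j$ and $\gamma\in\Gamma$ with $gn_1\in B_\ell$ and $\gamma^{-1}gn_1e^{-a}\in B_\ell$. These sets lie in a fixed compact set, and $\hat\nu^-(\mathcal T_j)\geq c$.

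Fix $\epsilon>0$ and a compact set $\cN\subset N^-$. The simple roots are bounded below on the $\cW_j$. So there is $\ell'$ such that, for such $(g,a,\gamma)$, both $gn$ and $\gamma^{-1}gne^{-a}$ lie in $B_{\ell'}$ for all $n\in\cN$. By Lusin's theorem, $\zeta\mapsto\nu_\zeta$ is continuous on compact sets $\cK$ of measure arbitrarily close to $1$. Apply Lemma \ref{l:transport} to $-\cW_j$ and to the image $F$ of $\{g'\in B_{\ell'+1} : g'\zeta^+\notin\cK\}$. For $\cK$ large and all $j$, the set of $g'\in B_{\ell'}$ such that
\[\gamma^{-1}g'e^{-a}\in B_{\ell'}\quad\text{and}\quad\gamma^{-1}g'\zeta^+\notin\cK\qquad\text{for some }a\in\cW_j,\ \gamma\in\Gamma\]
has measure at most $c\epsilon$. By Fubini's theorem, some $g\in\mathcal T_j$, with its pair $(a,\gamma)$, satisfies $\gamma^{-1}gn\zeta^+\in\cK$ for all $n\in\cN$ outside a set of $m_g$-measure at most $\epsilon$.

For such an $n=un_I$, with $u\in U^-$ and $n_I\in N_I^-$, we have
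\[R(gu)=e^{-a}\star R\big(\gamma^{-1}ge^{-a}\cdot e^aue^{-a}\big)~.\]
As $j\to\infty$, the element $\gamma^{-1}ge^{-a}$ stays bounded, $e^aue^{-a}$ tends to $1$ uniformly, and $e^a$ stays bounded modulo the split center of $L_I$. Since $R$ is continuous over $\cK$, these measures $R(gu)$ lie in a set whose diameter tends to $0$. Let $j\to\infty$, then $\epsilon\to0$ while $\cN$ exhausts $N^-$, and take a limit of the elements $g$. We get $g$ such that $\nu_g$ is a product on the cell.

This property depends only on $\eta=g\eta_0$, so it holds on the Zariski dense set $\Gamma\eta$. Let $V_\eta\subset\cF$ be the variety of flags not transverse to $\eta$. Choose inductively $\eta_1,\eta_2,\ldots$ in $\Gamma\eta$ so that $V_{\eta_i}$ contains no irreducible component of an intersection of the previous ones. No flag lies in more than $\dim\cF$ of these varieties, so $\nu(V_{\eta_i})\to0$. Write $\eta_i=k_i\eta_0$ with $k_i\in K$, and let $k$ be a limit point of $(k_i)$. The mass of $\nu_{k_i}$ outside the cell tends to $0$ on compact sets, so $\nu_k$ is a product.
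\end{proof}

\subsection{Holonomy}

\begin{proof}[Proof of Proposition \ref{p:wall}]
Whether $\nu_g$ is a product depends only on $g\zeta^-$. By Lemma \ref{l:hopf}, this holds on a non-empty closed $\Gamma$-invariant subset of $G/P_I^-$. Let $\Lambda^-$ be a minimal closed invariant subset of it, and $\Lambda^+$ a minimal closed invariant subset of the support of $\nu_I$. Every non-empty open subset of $\Lambda^\pm$ is Zariski dense, because finitely many of its translates cover $\Lambda^\pm$.

For $g\zeta^-\in\Lambda^-$, let $\bar R(g)$ be the second factor of $\nu_g$, normalized. It is continuous in $g$, and
\[\bar R(\gamma g)=\bar R(g)~,\qquad\bar R(gu^-)=\bar R(g)~,\qquad\bar R(gl)=l^{-1}\star\bar R(g)\]
for $\gamma\in\Gamma$, $u^-\in U^-$ and $l\in L_I$. Also $R(gu^-)=\bar R(g)$ for $\nu_I$-almost every $gu^-\zeta^+$. Set
\[\cG=\{g\in G : g\zeta^+\in\Lambda^+,\ g\zeta^-\in\Lambda^-\}~.\]
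If $g$ and $gu^+$ lie in $\cG$, with $u^+\in U^+$, then $\bar R(gu^+)=\bar R(g)$. Indeed, a flag $\zeta$ near $g\zeta^+$ can be written $gu_1\zeta^+=gu^+u_2\zeta^+$ with $u_1,u_2\in U^-$ near $1$, and then $gu^+u_2=gu_1p$ with $p\in P_I^+$ near $u^+$. For almost every such $\zeta$ we get $\bar R(gu^+)=p^{-1}\star\bar R(g)$, and we let $\zeta$ tend to $g\zeta^+$.

Fix $g_0\in\cG$, and let $\Sigma\subset L_I$ be the stabilizer of $\bar R(g_0)$. It is a closed subgroup. For $x\in U^-L_IU^+$, write $x=u^-\lv(x)u^+$. If $g_0x\in\cG$, then $g_0u^-$ and $g_0u^-\lv(x)$ also lie in $\cG$, so $\bar R(g_0x)=\lv(x)^{-1}\star\bar R(g_0)$. Hence $\lv(x)\in\Sigma$ in two cases:
\begin{itemize}
\item[(1)] $x\in g_0^{-1}\Gamma g_0$,
\item[(2)] $x=u^+u^-$ and $g_0x\in\cG$, since then $g_0u^+\in\cG$ and $\bar R(g_0x)=\bar R(g_0u^+)=\bar R(g_0)$.
\end{itemize}
By (1) and Zariski density, $\operatorname{Lie}\Sigma$ is an ideal of $\fl_I$. Let $\fs$ be a simple ideal of $\fl_I$ not contained in it. Then the identity component of $\Sigma$ centralizes $\fs$. The pairs $(u^+,u^-)$ near $(1,1)$ satisfying (2) are Zariski dense in $U^+\times U^-$, and for them $\lv(u^+u^-)$ lies in this identity component. So $\lv(u^+u^-)$ centralizes $\fs$ wherever it is defined.

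Differentiating in both variables, the $\fl_I$-component of $[X^+,X^-]$ centralizes $\fs$ for all $X^\pm\in\operatorname{Lie}U^\pm$. It is thus orthogonal to $\fs=[\fs,\fs]$ for the Killing form. By invariance of this form, $\fs$ centralizes $\operatorname{Lie}U^\pm$, so $\fs$ is an ideal of $\fg$. We conclude that $S_{I'}\subset\Sigma$.

Write $\cF_I=\cF_{I'}\times\cF''$, where $\cF''$ is the flag variety of $G''$. The group $K\cap S_{I'}$ is transitive on $\cF_{I'}$ and acts without density, so $\bar R(g_0)=\Leb\otimes\tau$. Let $2\rho'$ be the sum of the positive roots of $S_{I'}$, with multiplicities. The measure $\Leb$ is conformal with parameter $2\rho'$, so $(\phi-2\rho')(\sigma(e^a,\xi))$ is independent of $\xi\in\cF_{I'}$ for $a\in\fa\cap\operatorname{Lie}S_{I'}$. Evaluating on $W_{I'}\xi_0$ and averaging gives $\phi(a)=2\rho'(a)$. In particular $\scal\phi\alpha>0$ for $\alpha\in I'$.

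Over the open cell of flags transverse to $g_0\zeta^-$, the measure $\nu$ is therefore a product with respect to $G''$, and $R$ has the form $\Leb\otimes(\cdot)$ almost everywhere. The $\Gamma$-translates of this cell cover $G/P_I^+$, and any two of them meet in positive measure. So both facts hold globally. Since $e^{2\rho'(\beta^+(n))}d\Leb(n\xi_0)$ is a Haar measure of $N_{I'}^-$, the measures \eqref{e:leaf} are right invariant under $N_{I'}^-$, and so is $m$. Exchanging $\nu$ and $\nu^-$ gives the rest.
\end{proof}

\subsection{Regularity of the extremal direction}

\begin{prop}\label{p:regular}
No simple root vanishes on $\lambda$.
\end{prop}

\begin{proof}
Suppose that $I=\{\alpha\in\Pi : \alpha(\lambda)=0\}$ is non-empty. For $\alpha\in I$ we have $\scal\phi\alpha=-\alpha(v')\leq0$. We first show that $I$ is recurrent, unless $I=\Pi$.

Choose $\cN$ with $\nu(k\cN\xi_0)\geq c$ for all $k\in K$, which is possible by Zariski density and compactness. By \eqref{e:shadow}, the shadow $\gamma k'^{-1}\cN\xi_0$ of $\gamma=ke^{\mu(\gamma)}k'$ has measure at least $ce^{-\phi(\mu(\gamma))}$. If the shadows of $\gamma$ and $\gamma'$ meet, then \eqref{e:shadow} shows that $\mu(\gamma^{-1}\gamma')$ is within bounded distance of $\mu(\mu(\gamma')-\mu(\gamma))$. Consider the elements with $\mu(\gamma)$ within distance $\ell$ of $W(j\lambda+\fa_H)$. By sharpness, their shadows overlap at most $Ce^{C\ell}$ times. Summing over these elements, we get
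\begin{equation}\label{e:level}
\sum e^{-\phi(\mu(\gamma))}\leq Ce^{C\ell}\qquad\text{uniformly in }j~.
\end{equation}

Let $\alpha\in I$ and $\kappa_j=\kappa(j\lambda,y)$. If $\alpha$ vanishes on $\fa_H$, then $\alpha(\kappa_j)=0$. Otherwise $\alpha(v')>0$ by Lemma \ref{l:extremal}(iv). Let $a$ be close in direction to $\lambda$, with $\alpha(a)\leq-k$. Then $\mu(a)\in W_Ia$, so, with $s_\alpha$ the reflection in $\alpha$,
\[\phi(a)-\phi(\mu(a))=\scal{v'}{\mu(a)-a}\geq\scal{v'}{s_\alpha a-a}\geq ck~.\]
Use this with Lemma \ref{l:estimates}(a) and \eqref{e:level} near the direction $\lambda$, and Lemma \ref{l:estimates}(b) away from it. Then \eqref{e:compare} gives, for large $j$,
\[\Prob(\alpha(\kappa_j)\leq-k)\leq2\Prob(|y|>\ell)+Ce^{C\ell-ck}~.\]
Taking for $\ell$ a small multiple of $k$, the negative part of $\alpha(\kappa_j)$ has bounded expectation. But $\alpha(\kappa_j)$ has mean zero by Lemma \ref{l:drift}, so it is bounded in $L^1$. As $\kappa_j/j\to\lambda$, the set $I$ is recurrent with $\fb=\fa_H$.

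By Proposition \ref{p:wall} and the sign of $\scal\phi\alpha$, the set $I'$ is empty. So $I$ is the set of simple roots of a factor $G''$ along which $\nu$ splits. This is trivially true if $I=\Pi$ as well. The factor $\nu''$ of $\nu$ is conformal up to a character of $\Gamma$, hence conformal for the projection of $[\Gamma,\Gamma]$ to $G''$. Take a loxodromic element $g$ in this projection, with Jordan projection $u$. Let $E$ be a compact set of positive $\nu''$-measure in its basin of attraction, not containing the attracting flag. The sets $g^jE$ have bounded overlap and measure comparable to $e^{-j\phi(u)}$, so $\phi(u)>0$. This is impossible, since $u$ is dominant and $\scal\phi\alpha\leq0$ on $I$.
\end{proof}

\subsection{An upper bound for the corank}

Let $G_0$ be the product of those simple factors of $G_{ss}$ whose Haar measure is a direct factor of $m$. Let
\[G_{ss}=G_0\times G_1\times\dots\times G_s~,\]
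where $G_1\times\dots\times G_s$ is the finest decomposition of the remaining part along which $m$ is a product measure. Write $\fa=\fz\oplus\fa_0\oplus\dots\oplus\fa_s$. Let $\fz_1=\fz\cap\cL$, which is a linear subspace.

\begin{prop}\label{p:bound}
We have $\fa_0\subset W\cL$ and $r\leq\dim\fz_1+\rk G_0+s$.
\end{prop}

\begin{proof}
Let $J$ be the set of simple roots $\alpha$ such that $m$ is right invariant under $S_{\{\alpha\}}$. It contains the simple roots of $G_0$, and omits a root of every other simple factor. The measure $m$ is invariant under representatives of $W_J$ in $K$.

Let $w\in W_J$. By this invariance and Lemma \ref{l:drift}, almost every $y$ returns to a compact set along vectors $a_j$, $j$ in an infinite set of integers, with $a_j/j\to w\lambda$. By \eqref{e:sharp}, $D_y(w\lambda)=w\lambda$. Since $\lambda$ is regular, the vectors $w\lambda-\lambda$ span a space containing $\fa_0$. So $\fa_0\subset W\cL$.

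Let $\Phi$ be the set of positive roots that are not combinations of roots of $J$. For $i\geq1$, let $\omega_i$ be the sum of those belonging to $G_i$. It is $W_J$-invariant. Suppose that the inequality fails, and fix a projection $D$ in the essential range of $y\mapsto D_y$. Its image meets $\fz$ inside $\fz_1$. So it contains a vector $e\notin\fz$ with zero component in $\fa_0$ and $\omega_i(e)=0$ for all $i\geq1$. Set
\[\vartheta(q)=\min_{\alpha\in\Phi}\ \alpha(q)/\alpha(\lambda)~.\]
This function is superadditive, $\vartheta(q+t\lambda)=\vartheta(q)+t$, and $\{\vartheta\geq0\}=W_J\fa^+$. The roots of $\Phi$ span $\fa_1\oplus\dots\oplus\fa_s$, so $\vartheta(e)<0$.

\smallskip
\emph{Entering the cone.} For an integer $T>0$ and $y\in\Omega$, let $n(y)$ be the least integer $n$ with $\vartheta(\kappa(Te+n\lambda,y))\geq0$. It exists almost surely by Lemma \ref{l:drift}. Put
\[q(y)=\kappa(Te+n(y)\lambda,y)~,\qquad z(y)=y\cdot(Te+n(y)\lambda)~.\]
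By minimality, $0\leq\vartheta(q(y))\leq\chi(z(y))$, where $\chi(z)=C|\kappa(-\lambda,z)|$ is integrable. By the cocycle identity, as $T\to\infty$,
\begin{equation}\label{e:entry}
q(y)/T\longrightarrow D_y(e)-\vartheta(D_y(e))\lambda\quad\text{in probability.}
\end{equation}
For small $\epsilon$ and large $k$, the set
\[E=\{y : |y|\leq k,\ |D_y(e)-e|\leq\epsilon,\ \vartheta(\kappa(j\lambda,y))\geq j/2-k\text{ for all }j\geq0\}\]
has positive probability. Suppose that $y_1,y_2\in E$ have the same image $z$, with $j=n(y_1)-n(y_2)>0$. Then $y_2=y_1\cdot j\lambda$ and $q(y_1)=\kappa(j\lambda,y_1)+q(y_2)$, so $j/2-k\leq\chi(z)$. Each map $y\mapsto y\cdot(Te+n\lambda)$ preserves $\Prob$. Hence, for every Borel set $F$,
\[\Prob(y\in E,\ z(y)\in F)\leq\int_F(1+2k+2\chi)\,d\Prob~.\]
Take $F=\{|z|>k'\text{ or }\chi(z)>k'\}$, with $k'$ large and independent of $T$. With probability at least $\Prob(E)/2$, we then have $y\in E$, $|z(y)|\leq k'$ and $0\leq\vartheta(q(y))\leq k'$.

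\smallskip
\emph{The recurrent set.} Along a subsequence of $T$, and with probability bounded below, there are a fixed $w\in W_J$ and a fixed $\alpha\in\Pi\smallsetminus J$ such that $wq(y)\in\fa^+$ and $\alpha(wq(y))\leq C$. These vectors $wq(y)$ stay within bounded distance of a translate of
\[\fb=w(\R\lambda+\fa_H)\cap\ker\alpha~.\]
Since $\alpha(w\lambda)>0$, the space $w^{-1}\fb$ is transient. By invariance of $m$ under $w$, the space $\fb$ is transient too, and the $wq(y)$ are return vectors for a set of measure bounded below.

Take a weak limit of the law of $(\alpha'(wq(y)))_{\alpha'\in\Pi}$ in $[0,\infty]^\Pi$. It charges the stratum on which the finite coordinates are exactly those of some set $I\ni\alpha$. By \eqref{e:entry}, $q(y)/T$ is close to $e-\vartheta(e)\lambda$. This vector has a regular component in $\fa_0$ and is positive on each $\omega_i$. So $I$ contains no root of $G_0$ and omits a root of each $G_i$. In particular $I\neq\Pi$, and $I$ is recurrent.

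By Proposition \ref{p:wall}, $m$ splits along $G''$. Since $G''$ contains no $G_i$ and no factor of $G_0$, it is trivial. Thus $I=I'\subset J$, which contradicts $\alpha\notin J$.
\end{proof}

\section{The splitting of $\Gamma$}\label{s:split}

For $0\leq i\leq s$, let $\hat\Gamma_i$ be the projection of $\Gamma$ to $G_i$, and set
\[\hat\Gamma=\prod_i\hat\Gamma_i~,\qquad\Gamma_i=\Gamma\cap ZG_i~,\qquad\Delta_i=[\Gamma_i,\Gamma_i]\subset G_i~,\qquad\Delta=\prod_i\Delta_i~.\]
The groups $\pr\Gamma_i$ and $\Delta$ are normal in $\hat\Gamma$. Since $m$ is a product, left translation by $\hat\Gamma$ multiplies it by a character. We must show that $\pr\Gamma$ has finite index in $\hat\Gamma$.

\subsection{Density of the kernels}

\begin{lem}\label{l:discrete}
The group $\hat\Gamma$ is discrete.
\end{lem}

\begin{proof}
By Zariski density, the identity component of the closure of $\hat\Gamma_i$ is a product of simple factors. It leaves $m$ invariant, so it is trivial for $i\geq1$, by definition of $G_0$.

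The Zariski closure of $\pr\Gamma_0$ is normal in $G_0$. Let $G_0'$ be the complementary factor. The $G_0'$-component of $\gamma\in\Gamma$ is determined by the image of $\gamma$ in the discrete group $\hat\Gamma_1\times\dots\times\hat\Gamma_s$. Fix $a\in\fa$ and the components of $g\in B_\ell$ in $G_1,\dots,G_s$. The condition $ge^a\in\gamma B_\ell$ then leaves boundedly many choices for the $G_0'$-component of $\gamma$. Each choice confines the $G_0'$-component of $g$ to a set of Haar measure at most $Ce^{-c|a'|}$, where $a'$ is the component of $a$ in that factor. Thus $f_\ell(a)\leq C_\ell e^{-c|a'|}$.

If $G_0'$ were non-trivial, $f_\ell$ would decay exponentially in a cone around the regular vector $\lambda$. This contradicts \eqref{e:compare} and Lemma \ref{l:drift}. So $\Delta_0$ is discrete and Zariski dense in $G_0$, and its normalizer, which contains $\hat\Gamma_0$, is discrete.
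\end{proof}

\begin{lem}\label{l:kernels}
Each $\Delta_i$ is Zariski dense in $G_i$.
\end{lem}

\begin{proof}
Fix a ball $B=B_{\ell_0}$ with $m(B)>0$. Let $t\geq2$, $\hat\gamma\in\hat\Gamma\cap B_t$ and $g\in B$. Write
\[\hat\gamma^{-1}g=\gamma xne^a~,\qquad\gamma\in\Gamma,\ x\in\cC,\ n\in N_H^-,\ a\in\fa_H~.\]
Sharpness gives $|\mu(\gamma)|\leq Ct$, hence $|a|\leq Ct$. By Lemma \ref{l:discrete}, a $\Gamma$-orbit meets $\hat\gamma^{-1}B$ in a number of points bounded independently of $\hat\gamma$. Let $\chi(\hat\gamma)$ be the factor by which $\hat\gamma$ multiplies the measure of sets. By Lemma \ref{l:estimates}(c), the set of $g\in B$ admitting such an expression with $|\mu(n)|\geq\ell$ has measure at most
\[\chi(\hat\gamma)\,t^Ce^{-c\ell}~.\]
For $\ell=0$, this shows that the character $\chi$ decays at most polynomially along powers, so $\chi=1$. For $\ell=C\log t$, it shows that $|\mu(n)|\leq\ell$ on at least half of $B$.

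Given a finite family of elements $\hat\gamma\in\hat\Gamma\cap B_t$, there is therefore a single $g\in B$ such that, for half of them,
\[\hat\gamma\gamma\in g\exp(\BB_{Ct})B_{\ell+C}\quad\text{for some }\gamma\in\Gamma~.\]
The projection of this set contains at most $t^C$ elements of $\hat\Gamma$. Hence $\hat\Gamma\cap B_t$ meets at most $t^C$ cosets of $\pr\Gamma$.

Suppose that the Zariski closure of $\pr\Gamma_i=G_i\cap\pr\Gamma$ is a proper normal subgroup of $G_i$. The image of $\hat\Gamma_i$ in the quotient is Zariski dense, so it contains a free semigroup on two generators. This gives exponentially many cosets, a contradiction. So $\pr\Gamma_i$ is Zariski dense, and so is $\Delta_i$.
\end{proof}

\begin{lem}\label{l:rankone}
We have $r=\dim\fz_1+\rk G_0+s$. For $i\geq1$, some simple root of $G_i$ is positive on $\cL(\Delta_i)\smallsetminus\{0\}$, and the centralizer in $\hat\Gamma_i$ of a loxodromic element of $\Delta_i$ is virtually cyclic.
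\end{lem}

\begin{proof}
Choose non-zero vectors $u_i\in W\cL(\Delta_i)$ for $i\geq1$. By convexity of $\cL$ and Proposition \ref{p:bound}, the subspace
\[\fz_1\oplus\fa_0\oplus\R u_1\oplus\dots\oplus\R u_s\]
lies in $W\cL$. It meets $\fa_H$ trivially, and its dimension is at least $r$, so it is a complement of $\fa_H$. Letting only $u_i$ vary, we see that the symmetric set $W\cL(\Delta_i)\smallsetminus\{0\}$ avoids a hyperplane. It is thus disconnected. It would be connected if the convex set $\cL(\Delta_i)\smallsetminus\{0\}$ met the wall of every simple root of $G_i$. So it misses some wall $\ker\alpha$. This argument is due to Kassel \cite{Kas08}.

After conjugation, the centralizer of a loxodromic element is a discrete subgroup of $MA$. Suppose that its image in $\fa_i$ spans at least a plane, and fix such a plane $V$ spanned by elements of the image. The set $\{a : \alpha(\mu(a))>0\}$ is a disjoint union of open convex cones not containing $0$. So every closed half-plane of $V$ contains a non-zero vector with $\alpha(\mu(a))=0$. It follows that there are such vectors $a_1,\dots,a_k$ with sum $0$.

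For large $t$, choose $z_1,\dots,z_k$ in the centralizer, with product $1$, such that $z_j$ is within bounded distance of $e^{ta_j}$. By \eqref{e:product}, there are bounded $f_j\in\Delta_i$ such that $z_1f_1z_2\cdots f_{k-1}z_k$ has Cartan projection $t\sum\mu(a_j)+O(1)$. This element lies in the normal subgroup $\Delta_i$. So $\cL(\Delta_i)$ contains a non-zero vector of $\ker\alpha$, a contradiction.
\end{proof}

\subsection{A large centralizer}

We no longer need $m$. Apply Lemma \ref{l:extremal} to the function equal to $0$ on $W\cL(\Delta)$ and to $-\infty$ elsewhere, and let $\lambda,v',\phi,\fa^+$ now denote the new data. Put $\hat\lambda=\lambda/|\lambda|$ and $c_1=c_0|\lambda|$. Then $\phi=c_1\hat\lambda-v'$, $\scal{v'}{\hat\lambda}=c_1$, and
\begin{equation}\label{e:top}
\scal{v'}{\mu(g)}\leq c_1|\mu(g)|+O(1)\qquad\text{for }g\in\cC^{-1}\Delta\cC~.
\end{equation}

\begin{prop}\label{p:flat}
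After conjugating $\Gamma$, there is a loxodromic element $\delta\in\Delta\cap MA$ with the following property. If $x=e^bnk$ belongs to $Z\hat\Gamma\cC$, with $b\in\fa$, $n\in N_H^-$ and $k\in K$, then $n$ lies in a fixed compact set.
\end{prop}

\begin{proof}
Fix $\Theta$ large, then $\epsilon$ small. By Benoist's theorem there is a loxodromic $\delta\in\Delta$ whose Jordan projection $u$ has direction $\hat u$ within $\epsilon$ of $\hat\lambda$. Conjugate $\Gamma$ so that $\delta\in Me^u$. Below, $O(1)$ may depend on $\delta$, but $C$ depends neither on $\delta$, nor on $\Theta$ and $\epsilon$.

Set $t=|\mu(n)|$, $\beta=\beta^+(n^{-1})$ and $g_j=n^{-1}\delta^jn$. Since $\hat\Gamma$ normalizes $\Delta$, the elements $g_j=kx^{-1}\delta^jxk^{-1}$ satisfy \eqref{e:top}.

Take a proximal irreducible representation of $G_{ss}$ whose highest weight $\chi$ is a positive multiple of a vector $\epsilon$-close to the semisimple part of $v'$. The projector $\mathsf p$ onto the highest weight line is a polynomial in $\delta$, and $\|n^{-1}\mathsf pn\|=e^{\chi(\beta)}$. So, among boundedly many consecutive values of $j$, one satisfies $\chi(\mu(g_j))\geq\chi(ju+\beta)-O(1)$. We can thus find $j$ with $j|u|=\Theta t+O(1)$ and
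\[\scal{v'}{\mu(g_j)}\geq\scal{v'}{ju+\beta}-C\epsilon\Theta t-O(1)~.\]

On the other hand, in the symmetric space $G/K$,
\[|\mu(g_j)|\leq\operatorname{dist}(nK,e^{ju/2}K)+\operatorname{dist}(nK,e^{-ju/2}K)~.\]
In non-positive curvature, let a point be at distance $t$ from the origin of a geodesic ray, and let $t'\geq2t$. Its distance to the point of parameter $t'$ is at most $t'+Ct^2/t'$ plus its Busemann function. At $nK$, the Busemann functions of our two rays are $\scal{\hat u}\beta$ and $0$. Hence
\[|\mu(g_j)|\leq j|u|+\scal{\hat u}\beta+Ct/\Theta+O(1)~.\]
Combining the two estimates with \eqref{e:top} gives
\[-\phi(\beta)\leq C(\epsilon\Theta+1/\Theta)\,t+O(1)~.\]
By Lemma \ref{l:extremal}(iii), the left side is at least $ct-C$. For suitable $\Theta$ and $\epsilon$, this bounds $t$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{t:dense}]
Let $\hat C$ and $C_\Gamma$ be the centralizers of $\delta$ in $\hat\Gamma$ and in $\Gamma$. They are discrete subgroups of $MA$, and their ranks are the dimensions they span in $\fa$. Suppose that $g\in Z\hat\Gamma$ and $g\cC$ meets $e^bH$. By Proposition \ref{p:flat}, $g$ is within bounded distance of $e^bA_H$. So $g^{-1}\delta g$ is bounded in $\Delta$, and takes finitely many values. Hence $\pr g\in\hat CF$ for a fixed finite set $F$. If $g\in\Gamma$, then likewise $g$ is within bounded distance of $C_\Gamma$.

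For every $b\in\fa$, some $\gamma\cC$ meets $e^bH$. So $C_\Gamma$ spans $\fa/\fa_H$. By Lemma \ref{l:rankone},
\[r\leq\rk C_\Gamma\leq\rk\hat C\leq\rk G_0+s=r-\dim\fz_1~.\]
This proves (iii), and shows that $\fz_1=0$ and that $\pr C_\Gamma$ has finite index in $\hat C$. Since $\hat C$ is the product of its intersections with the $G_i$, a finite index subgroup of $\hat C$ lies in $\prod\pr\Gamma_i$.

Given $\hat\gamma\in\hat\Gamma$, write $\hat\gamma^{-1}\in\gamma\cC H$. Then $\hat\gamma\gamma\cC$ meets $H$, so $\hat\Gamma=\hat CF\pr\Gamma$. The group $\prod\pr\Gamma_i$ is normal in $\hat\Gamma$ and contained in $\pr\Gamma$. Therefore $\pr\Gamma$ has finite index in $\hat\Gamma$. It follows that $\pr\Gamma_i=G_i\cap\pr\Gamma$ has finite index in $\hat\Gamma_i$, and that $\prod\Gamma_i$ has finite index in $\Gamma$.

Let $i\geq1$. As a virtual direct factor of $\Gamma$, the group $\Gamma_i$ is finitely generated and quasi-isometrically embedded in $G$. Since $\fz_1=0$, the first paragraph of the proof of Lemma \ref{l:rankone} applies to $\cL(\Gamma_i)$. So $\alpha(\mu(\gamma))\geq c|\gamma|-C$ on $\Gamma_i$ for some simple root $\alpha$. By \cite{KLP}, this implies that $\Gamma_i$ is word hyperbolic and Anosov with respect to $\alpha$, which is (ii).

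For (i), we pass to torsion-free subgroups and use Kobayashi's criterion \cite{Kob89}. Write $d(G)=\dim G/K$. A torsion-free discrete group acting properly on $G/H$ has cohomological dimension at most $d(G)-d(H)$, with equality exactly when the action is cocompact. Let $\Lambda$ be a torsion-free uniform lattice of $G_0$ and $\Gamma'=\prod_{i\geq1}\Gamma_i$. The Cartan projection of $\Lambda\times\Gamma'$ stays within bounded distance of $\cL$, because $\cL$ is convex and contains $\fa_0\cap\fa^+$. So this group acts properly, and
\[d(G_0)+\cd\Gamma'\leq d(G)-d(H)\leq\cd\Gamma_0+\cd\Gamma'~.\]
The discrete group $\pr\Gamma_0$ has cohomological dimension $d(G_0)$, so it is cocompact in $G_0$.
\end{proof}

\section{Compact quotients of group manifolds}\label{s:group}

Let $G$ be simple, and let $\Gamma\subset G\times G$ act properly and cocompactly on $G$. The corank is $\rk G$. We freely pass to finite index subgroups, so $\cd\Gamma=d(G)$. When the Zariski closure $L$ of $\Gamma$ is reductive, we denote its two projections by $L'$ and $L''$.

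\begin{lem}\label{l:factor}
If $L$ is reductive, then $\fg=\fl'+\fl''$.
\end{lem}

\begin{proof}
The space $L'\backslash G/L''$ is compact. A polynomial on $G$ which is left $L'$-invariant and right $L''$-invariant is thus bounded. It is then constant on cosets of unipotent one-parameter subgroups, hence constant. Conjugate $L'$ and $L''$ so that they are stable under the same Cartan involution. By the Peter--Weyl theorem, the compact forms satisfy $G_u=L_u'L_u''$. So $L'_u$ is transitive on $G_u/L''_u$, and $\fg=\fl'+\fl''$. The complexifications satisfy the same relation, which is unaffected by conjugating either subgroup.
\end{proof}

Onishchik \cite{Oni} listed the decompositions of a complex simple Lie algebra as a sum of two proper reductive subalgebras. We use two features of his list.
\begin{itemize}
\item The summands have isomorphic simple ideals only for $\mathfrak{so}_8=\mathfrak{so}_7+\mathfrak{spin}_7$.
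\item For $\mathfrak{sl}_n$, the integer $n$ is even, one summand is $\mathfrak{sp}_n$, and the other is $\mathfrak{sl}_{n-1}$ or $\mathfrak{gl}_{n-1}$.
\end{itemize}

\subsection{Indecomposable groups}

\begin{proof}[Proof of Theorem \ref{t:group}]
By Theorem \ref{t:main}, $\Gamma$ is an irreducible lattice of higher rank. By the superrigidity and arithmeticity theorems \cite{Mar}, $L$ is semisimple and the simple ideals of its complexified Lie algebra are all isomorphic. By Theorem \ref{t:dense}, $\Gamma$ is a uniform lattice in $L$. So $L$ acts properly, $d(L)=d(G)$ and $\rk L=\rk G$.

Suppose that $L'=G$. Then $L$ has a single non-compact factor, isogenous to $G$. If this factor mapped onto $L''$, it would be the graph of an automorphism, and would not act properly. So $L''$ is compact, and $\Gamma$ is of lattice type. The case $L''=G$ is symmetric.

Suppose that both projections are proper. Let $\fs$ be a simple ideal of the complexification of $\fg$. If the ideals of $L$ have type $\fs$, then $G$ is complex and $\fl',\fl''$ are real forms, with $\fg=\fl'\oplus\fl''$. This is impossible, because the product of the two conjugations fixes a non-zero subalgebra, which is stable under both and thus meets $\fl'\cap\fl''$.

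Otherwise $\fs=\mathfrak{so}_8$, and $L$ has at most two factors, of type $B_3$. The pair $(\rk,d)$ of such a non-compact factor is $(1,6)$, $(2,10)$, $(3,12)$ or $(3,21)$. That of $G$ is $(2,12)$, $(3,15)$, $(4,16)$ or $(4,28)$. The only match is $\SO(6,2)$ with two copies of $\SO(6,1)$. Their intersection would be compact of dimension $14$, but $\SO(6)$ has no such subgroup.
\end{proof}

\subsection{The case of $\SL(n,\R)$}

We use two known facts. A group acting properly on $\SL(n,\R)/\Sp(n,\R)$ is virtually abelian \cite{Ben96}, where $\Sp(n,\R)$ is the symplectic group in even dimension $n$. For $n\geq3$, a torsion-free Anosov subgroup of $\SL(n,\R)$ has cohomological dimension at most $n-1$ \cite{CT}.

\begin{proof}[Proof of Theorem \ref{t:sl}]
By Theorem \ref{t:group}, it suffices to exclude decomposable groups. By Proposition \ref{p:semisimple}, we may assume that $L$ is reductive. By Lemma \ref{l:factor}, after exchanging the factors, either $L'=G$, or $L'=\Sp(n,\R)$ and $[L'',L'']=\SL(n-1,\R)$.

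The factors of $\Gamma$ commute and $L'$ is simple. So exactly one indecomposable factor $\Gamma_1$ projects non-trivially to $L'$. Write $\Gamma=\Gamma_1\times\Gamma'$, with $\Gamma'\subset\{1\}\times G$ infinite.

Suppose that $\Gamma_1$ is a lattice of higher rank. If $L'=G$, then $\cd\Gamma_1\geq d(G)$, which leaves no room for $\Gamma'$. Otherwise $\Gamma_1$ projects trivially to $L''$, whose simple factor has a different type. Then $\Gamma'$ is Zariski dense in $L''$ and acts properly on $G/\Sp(n,\R)$, which is impossible.

So $\Gamma_1$ is hyperbolic, and Anosov with respect to a root of some simple factor of $L$. If this factor maps non-trivially to $L''$, the second projection embeds $\Gamma$ as a discrete subgroup of $G$. By cohomological dimension the image is a lattice, which is indecomposable. Hence the first projection of $\Gamma_1$ is Anosov, and
\[\cd\Gamma'\geq d(G)-(n-1)~,\]
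while the ranks of the factors of $\Gamma'$ add up to $n-2$. Let $Q\subset G$ be the Zariski closure of $\Gamma'$. It is reductive, of rank at least $n-2$, and $d(Q)\geq\cd\Gamma'$.

If $Q$ preserves a splitting $\R^a\oplus\R^b$, then $d(Q)\leq d(G)-ab$. Equality must hold, with $ab=n-1$. So $\Gamma'$ is a uniform lattice in a group of rank $n-1$, a contradiction.

If $Q=G$, then $\Gamma'$ is indecomposable of rank $n-2$. So it is Anosov and $n=3$. Then $\cd\Gamma'\leq2<d(G)-2$, a contradiction.

In the remaining case, $Q$ is a proper irreducible subgroup. Such a group has rank at most $n/2$, so $n\leq4$. The inequality $d(Q)\geq d(G)-(n-1)$ leaves only $Q=\Sp(4,\R)$, in which $\Gamma'$ is a uniform lattice. The second projection of $\Gamma_1$ centralizes $Q$, so it is trivial. Then $\Gamma_1$ acts properly on $G/Q$, again a contradiction.
\end{proof}

\appendix

\section{Reduction to the Zariski dense case}

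This appendix deduces Theorem \ref{t:main} from Theorem \ref{t:dense}. Here $G/H$ is any reductive homogeneous space. Passing to a finite index subgroup, we assume that $\Gamma$ is torsion-free and contained in the identity component $L$ of its Zariski closure. We first remove the unipotent radical of $L$, then restrict the action to an orbit of $L$.

\begin{prop}\label{p:semisimple}
Let $\pi:L\to L_0$ be the projection to a Levi subgroup. Then $\pi$ is injective on $\Gamma$, and $\pi(\Gamma)$ is discrete and acts properly and cocompactly on $G/H$.
\end{prop}

\begin{proof}
Let $p=d(G)-d(H)$. Integrating the volume form of $G/H$ along the fibers of $G/(K\cap H)\to G/K$ gives a class in the continuous cohomology $H_c^p(G)$, whose value on the fundamental class of $\Gamma$ is the volume of the quotient \cite[Sections 1 and 2]{Tho15}. The representation $\pi|_\Gamma$ is a limit of conjugates of the inclusion, so it pulls this class back to the same non-zero class. Hence $H_c^p(L_0)\to H^p(\Gamma,\R)$ is non-zero.

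Let $\Gamma_R$ be the intersection of $\Gamma$ with the solvable radical of $L$. It is polycyclic, of some Hirsch length $h$. By Auslander's theorem \cite[Theorem 8.24]{Rag} and Zariski density, $\bar\Gamma=\Gamma/\Gamma_R$ is discrete in the semisimple quotient of $L$, and we may assume it torsion-free. By \cite[Theorem 5.5]{Bie}, $\cd\bar\Gamma=p-h$.

Let $k$ be the dimension of the span of the image of $\Gamma_R$ in the split center of $L_0$. The algebra $H^*_c(L_0)$ is generated by the cohomology of the semisimple quotient and by the characters of the split center. All of these generators come from $\bar\Gamma$, except for $k$ characters. So $p\leq\cd\bar\Gamma+k$, that is, $k\geq h$. Thus $\Gamma_R$ maps properly to the split center. It follows that $\pi|_\Gamma$ is proper, and therefore injective.

Since $\pi(\Gamma)$ has reductive Zariski closure, its Cartan projections are within bounded distance of its Jordan projections \cite[Theorem 4.12]{GGKW}. These are Jordan projections of elements of $\Gamma$, so they lie in the limit cone of $\Gamma$. By sharpness and the properness criterion \cite{Ben96}, $\pi(\Gamma)$ acts properly. It acts cocompactly by Kobayashi's criterion.
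\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:semisimple}, we may assume that $L$ is reductive, and, after conjugation, stable under the Cartan involution. The orbit $L/(L\cap H)$ is then closed in $G/H$, so $\Gamma$ acts on it properly and cocompactly. Let $H'$ be the identity component of $L\cap H$, and $r'$ the corank of $L/H'$.

Dividing by its maximal compact normal subgroup, we may write $L=Z\times G_{ss}$. The group $\Gamma\cap Z\simeq\Z^k$ is central and injects into the finitely generated abelian image of $\Gamma$ in $Z$. So it is virtually a direct factor. Dividing by its linear span lowers the corank by $k$, and brings us to the setting of Theorem \ref{t:dense}, unless the quotient group is trivial. Splitting $\Gamma_0$ into irreducible lattices, of which those of rank one are hyperbolic, we obtain the required decomposition, with total rank $r'$.

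It remains to see that $r'=r$. The group $\Z^k\times C_\Gamma$, with $C_\Gamma$ as in the proof of Theorem \ref{t:dense}, spans a subspace of dimension $r'$ of a Cartan subspace. This subspace acts properly on $G/H$, so $r'\leq r$.

Conversely, let $\fa'$ be a Cartan subspace of $H'$, and $Q$ the parabolic subgroup of $G$ defined by a generic element of $\fa'$. Choose Iwasawa subgroups $S_L\subset L\cap Q$, $S_H\subset H\cap Q$ and $AN\subset Q$ containing $\exp\fa'$. Conjugate $S_L$ and $S_H$ into $AN$ by elements of $Q$. This does not move $\fa'$ modulo the unipotent radical of $Q$. Since $L\backslash G/H$ is compact, so is $S_L\backslash AN/S_H$. Therefore the images of $S_L$ and $S_H$ in $A$ generate $A$. Both contain $\exp\fa'$, so $\rk G\leq\rk L+\rk H-\rk H'$. This is $r\leq r'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
If $r\geq2$, the group $\Gamma$ contains $\Z^2$, so it is not hyperbolic. If $r\leq1$, it has at most one factor, which is hyperbolic. If $r\geq2$ and $\Gamma$ is indecomposable, then it is an irreducible lattice of higher rank. Its Zariski closure is semisimple \cite{Mar}, and Theorem \ref{t:dense} shows that $\Gamma$ is a uniform lattice in it.
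\end{proof}

\end{document}
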